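\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}

\begin{document}
\title{A computational efficiency bound for honest inference\\ on sparse precision matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The de-sparsified Lasso gives honest confidence intervals of length of order $n^{-1/2}$ for an entry of a $p\times p$ precision matrix with row sparsity $s=o(\sqrt n/\log p)$. The lower bounds which justify this condition require $p>s^2$, and they are silent when $p$ is proportional to $n$. Under the planted clique hypothesis, we determine what polynomial-time methods can achieve in that regime, including the exact constant. If $s\ge n^{1/2+\delta}$ and $p/n\to\gamma$, the local asymptotic minimax variance of such methods is the classical bound divided by $1-\gamma$ when $\gamma<1$, and it is infinite when $\gamma\ge1$. Above the square-root threshold it is therefore optimal to ignore sparsity and invert the sample covariance matrix, and for $p\ge n$ no polynomial-time interval has length of order $n^{-1/2}$. The same holds for a regression coefficient. The bound is computational in nature: an exhaustive search violates it. We also show that the rate of the de-sparsified nodewise Lasso has the best exponent attainable in polynomial time whenever $p\ge n^{1+\delta}$.
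\end{abstract}

\section{Introduction}
This paper is about interval estimation for one entry of a large inverse covariance matrix. The data form an $n\times p$ matrix $\mathbf X$ with independent $\mathcal N(0,\Theta^{-1})$ rows. The non-zero entries of $\Theta$ define the conditional independence graph of the variables, and the usual model is
\[
\G(s,L):=\{\Theta=\Theta^T:\ \max_i\|\Theta e_i\|_0\le s,\ \ I/L\preceq\Theta\preceq LI\}.
\]
An interval is called honest if its asymptotic coverage holds uniformly over this class.

Two constructions of honest intervals for $\Theta_{ij}$ are available. Put $\sigma_{ij}^2:=\Theta_{ii}\Theta_{jj}+\Theta_{ij}^2$. The de-sparsified nodewise Lasso of \citet{jvdg17} is asymptotically normal with variance $\sigma_{ij}^2/n$ if $s=o(\sqrt n/\log p)$. The rescaled inverse of the sample covariance matrix needs no sparsity, but it needs $p<n$ and has the larger variance $\sigma_{ij}^2/(n-p)$.

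Much room is left between the two, since the columns of $\Theta$ can be estimated consistently as long as $s=o(n/\log p)$. Take $s=n^{0.51}$. For $p=n/2$ one might expect sparsity to recover part of the lost factor $2$ in the variance. For $p=2n$ one might expect some interval of length $\mathcal O(n^{-1/2})$ to survive. We show that no polynomial-time method does either, unless planted cliques can be detected well below the square-root size.

\subsection{Overview of related work}
De-sparsified estimators originate in \citet{zz}, \citet{vdg14} and \citet{jm14}. For precision matrices they were developed by \citet{ren} and \citet{jvdg17}, and their efficiency in the very sparse regime is treated in \citet{jvdg18}. The sparsity condition can be relaxed if the covariance of the design is known \citep{jm18,bz}.

For unknown covariance, \citet{ren} proved the minimax lower bound $n^{-1/2}+s\log p/n$ under the condition $p\ge s^{\nu}$ with $\nu>2$. \citet{cg} proved its analogue in regression. If $p=\mathcal O(n)$, this condition forces $s=o(\sqrt n/\log p)$, and the bound reduces to $n^{-1/2}$. Obstacles to inference in dense models were found by \citet{vg} and \citet{kv}, and \citet{lu} obtained the minimax rate for a linear functional in dense regression with $p/n>1$. These results use dense parameters and do not apply to $\G(s,L)$.

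Computational lower bounds in statistics based on planted cliques go back to \citet{br} and \citet{mw}. They usually concern rates. Exact error probabilities of polynomial-time tests were studied by \citet{moitra} and \citet{nr}; see also \citet{hs} and \citet{nw}. \citet{xh} give computational evidence for barriers in testing linear functionals with general loadings in sparse regression.

\subsection{Contributions and outline}
Our main result, Theorem \ref{main}, is a local asymptotic minimax theorem for polynomial-time estimators. It has the form of the H\'ajek--Le Cam bound, with the sample size $n$ replaced by $(n-p)_+$. Together with the two constructions above, it gives the length of the shortest honest polynomial-time interval:
\[
\frac{2\Phi^{-1}(1-\alpha/2)\,\sigma_{ij}}{\sqrt{n}}\times
\begin{cases}
1 & \text{if } s=o(\sqrt n/\log p),\\
(1-\gamma)^{-1/2} & \text{if } s\ge n^{1/2+\delta}\text{ and } p/n\to\gamma<1,\\
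\infty & \text{if } s\ge n^{1/2+\delta}\text{ and } \liminf p/n\ge1.
\end{cases}
\]
Theorem \ref{rates} shows that the exponent in the rate $s\log p/n$ cannot be improved in polynomial time when $p\ge n^{1+\delta}$, even if $s\gg\sqrt p$. Both theorems assume the planted clique hypothesis. Proposition \ref{gap} shows, without that hypothesis, that Theorem \ref{main} is false for unrestricted estimators.

Section \ref{sec:paths} describes the least favourable perturbations. The results are stated in Section \ref{sec:results} and compared with earlier work in Section \ref{sec:comparison}. Section \ref{sec:conclusions} lists what remains open. All proofs are in the Supplementary material.

\medskip\noindent
\textit{Notation.} We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, $\|x\|_0$ for the number of non-zero entries and $e_i$ for the standard basis vectors. The standard normal density and distribution function are $\varphi$ and $\Phi$. The letter $Z$ denotes an array of independent standard normal variables, independent of everything else, and $\|g\|_{L_2}^2:=\E g(Z)^2$. For a multi-index $\alpha$, $h_\alpha$ is the corresponding product of monic Hermite polynomials. We put $(q)_r:=q(q-1)\cdots(q-r+1)$. The subscripts $(11),(12),(21),(22)$ refer to the blocks of a matrix when the first two coordinates are separated from the rest. The constants $C,c>0$ do not depend on $n$.

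\section{Path perturbations}\label{sec:paths}
Fix $0<\epsilon\le1/100$ and let
\[
k:=\lfloor n^{1/2-\epsilon}\rfloor,\qquad \kappa:=k/\sqrt n,\qquad \lambda:=\kappa^4,\qquad b:=\sqrt{k/n}.
\]
Let $x,x'\in\R^n$ satisfy $\|x\|^2,\|x'\|^2\le2k$. A \emph{path} of length $r$ on $q$ columns, with ends $x,x'$ and sign $\omega\in\{\pm1\}$, is the random $n\times q$ matrix
\begin{equation}\label{path}
S:=\sqrt\lambda\sum_{l=1}^r(f_{l-1}-f_l)u_l^T,\qquad
f_0:=\xi_0+x,\quad f_r:=\xi_r+\omega x',\quad f_l:=\xi_l\ \ (0<l<r).
\end{equation}
Here $\xi_0,\dots,\xi_r$ are independent $\mathcal N(0,I_n)$ vectors. The supports of $u_1,\dots,u_r\in\R^q$, called \emph{blocks}, are uniformly chosen disjoint sets of size $k$. The non-zero entries of the $u_l$ are $\pm k^{-1/2}$ with independent uniform signs.

To see the connection with precision matrices, let $\mathbf Y$ be an $n\times2$ standard normal matrix, and take $x=b\mathbf Ye_1$ and $x'=b\mathbf Ye_2$. Given the $u_l$, the rows of $(\mathbf Y,S+Z)$ are independent and Gaussian. Their precision matrix differs from the identity on only $rk+2$ variables, and its $(1,2)$ entry is $-\omega b^2\lambda^r(1+o(1))$.

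The idea of the proof is as follows. Reversing $\omega$ moves this entry by about $2\kappa\lambda^r/\sqrt n$. To a polynomial-time test, the reversal looks like a shift of a standard normal variable by $2\kappa\lambda^r(n/q)^{r/2}$. Paths of length $r$ thus act as a submodel with Fisher information $(n/q)^r$. Different lengths turn out to be orthogonal, so their inverse informations add up. A direct perturbation of the law of $\mathbf Y$ supplies the term $r=0$, and the total is $\sum_{r\ge0}(q/n)^r=1/(1-q/n)_+$.

A single path moves the entry by much less than $n^{-1/2}$, so we superpose polynomially many. The effect of each one on a test must then be known up to a polynomially small error. It will be expressed through the polynomial
\begin{equation}\label{ell}
\ell_r^\omega:=\sum_{1\le|\alpha|\le D}\frac{\E S^\alpha}{\alpha!}\,h_\alpha,\qquad D:=\max\{2r,\lceil5/\epsilon\rceil\}.
\end{equation}

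\section{Theoretical results}\label{sec:results}
An estimator, test or interval is called \emph{polynomial-time} if it is computed by randomized Boolean circuits of size $n^{\mathcal O(1)}$ from the data rounded to $n^{\mathcal O(1)}$ binary digits. This includes all randomized polynomial-time algorithms, and it allows the method to depend on $s$, $L$ and the centre $\Theta_0$ below. A test is identified with its rejection probability $\psi\in[0,1]$. We use the following conditions, in which $\delta>0$ and $L>1$ are fixed.
\begin{enumerate}[label=A\arabic*]
\item\label{pc} (Planted clique hypothesis) Let $\epsilon>0$ and let $(N,k)$ run through any sequence with $N\to\infty$ and $k\le N^{1/2-\epsilon}$. No randomized circuits of size $N^{\mathcal O(1)}$ distinguish the random graph $G(N,1/2)$ from the same graph with a clique planted on $k$ uniformly chosen vertices, with both error probabilities tending to zero.
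\item\label{dim} (Dimension) $p\to\infty$, $p\le n^C$ and $\min(p/n,1)\to\gamma\in[0,1]$.
\item\label{spar} (Sparsity) $s\ge n^{1/2+\delta}$.
\item\label{centre} (Centre) $\Theta_0\in\G(s_0,L)$ with $s_0=n^{o(1)}$.
\end{enumerate}
In \ref{dim}, the value $\gamma=1$ covers every $p\ge n$. Condition \ref{pc} excludes only nearly perfect detection. The next lemma turns it into an expansion of the power of any polynomial-time test.

\begin{lemma}\label{transfer}
Assume \ref{pc}. Fix $r$ and $\epsilon$, let $cn\le q\le n^C$, and let $S$ be a path as in \eqref{path}. For every polynomial-time test $\psi$ and all large $n$,
\[
\big|\E\psi(S+Z)-\E\psi(Z)-\E[\psi(Z)\ell_r^\omega(Z)]\big|\le n^{-2}.
\]
\end{lemma}

Let $\U(\Theta_0,s)$ be the set of matrices $\Theta_0+\Delta$ such that $\Delta$ is symmetric, vanishes outside a principal submatrix of order at most $s/2$, and satisfies
\[
\|\Delta\|\le1/\log n,\qquad \|\Delta e_i\|\le n^{-1/5},\qquad|\Delta_{ij}|\le n^{-1/3}\qquad(i,j\in\{1,2\}).
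\]
Under \ref{spar} and \ref{centre}, this shrinking neighbourhood is eventually contained in $\G(s,L')$ for any $L'>L$. Let $v,v'$ be non-zero vectors supported on the first two coordinates, and put
\[
\theta:=v^T\Theta v',\qquad \sigma^2:=(v^T\Theta_0v)(v'^T\Theta_0v')+(v^T\Theta_0v')^2 .
\]
After relabelling the variables, this covers every diagonal and off-diagonal entry of $\Theta$. The classical efficiency bound for $\theta$ is $\sigma^2$.

\begin{theorem}[Computational efficiency bound]\label{main}
Assume \ref{pc}--\ref{centre}. For every polynomial-time estimator $\hat\theta$ and every $z>0$,
\begin{equation}\label{cover}
\limsup_{n\to\infty}\ \inf_{\Theta\in\U(\Theta_0,s)}\PP_\Theta\big(\sqrt n\,|\hat\theta-\theta|\le z\sigma\big)\le2\Phi\big(z\sqrt{1-\gamma}\big)-1 .
\end{equation}
Moreover, with the convention $1/0=\infty$,
\begin{equation}\label{mse}
\liminf_{n\to\infty}\ \sup_{\Theta\in\U(\Theta_0,s)}\frac{n\,\E_\Theta(\hat\theta-\theta)^2}{\sigma^2}\ge\frac1{1-\gamma}.
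\end{equation}
\end{theorem}

\subsection{Shortest honest intervals}\label{sec:ci}
Fix $\alpha\in(0,1)$. Let $z_*$ be the infimum of those $z$ for which some polynomial-time interval $\hat I$ satisfies
\[
\liminf_{n\to\infty}\inf_{\Theta\in\G(s,L)}\PP_\Theta(\Theta_{ij}\in\hat I)\ge1-\alpha,\qquad
\sup_{\Theta\in\G(s,L)}\PP_\Theta\big(|\hat I|>2z\sigma_{ij}/\sqrt n\big)\to0 .
\]

\begin{cor}\label{ci}
Assume \ref{pc} and \ref{dim}.
\begin{enumerate}[label=(\roman*)]
\item If $2\le s=o(\sqrt n/\log p)$, then $z_*=\Phi^{-1}(1-\alpha/2)$.
\item If $s\ge n^{1/2+\delta}$, then $z_*=\Phi^{-1}(1-\alpha/2)/\sqrt{1-\gamma}$. For $\gamma<1$ this value is attained by inverting the sample covariance matrix.
\end{enumerate}
\end{cor}
Part (i) is known and is included to display the transition at $s=\sqrt n$. The bound carries over to linear regression, even when both the coefficient vector and the precision matrix of the design are sparse.

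\begin{cor}\label{reg}
Assume \ref{pc}--\ref{centre}. Let $\beta:=-\Theta_{12}/\Theta_{11}$ be the coefficient of the second variable in the regression of the first variable on all the others. Then \eqref{cover} and \eqref{mse} hold for polynomial-time estimators of $\beta$, with
\[
\sigma^2=\frac{\operatorname{var}_{\Theta_0}(X_1\mid X_2,\dots,X_p)}{\operatorname{var}_{\Theta_0}(X_2\mid X_3,\dots,X_p)}.
\]
\end{cor}
For $\gamma<1$, the resulting bound $\sigma^2/(1-\gamma)$ is the asymptotic variance of ordinary least squares.

\subsection{Rates of convergence}\label{sec:rates}
When $p$ exceeds $n$ by a power of $n$, paths of one large fixed length determine the exponent of the error.

\begin{theorem}[Rates of convergence]\label{rates}
Assume \ref{pc}, $n^{1+\delta}\le p\le n^C$ and $\sqrt n\le s\le n$. For every $\epsilon_0>0$, every pair $(i,j)$ and every polynomial-time estimator $\hat\theta$,
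\[
\liminf_{n\to\infty}\ \sup_{\Theta\in\G(s,L)}\PP_\Theta\big(|\hat\theta-\Theta_{ij}|\ge s/n^{1+\epsilon_0}\big)\ge1/2 .
\]
\end{theorem}
For $s=o(n/\log p)$, Theorem 2 of \citet{jvdg17} bounds the error of the de-sparsified nodewise Lasso in supremum norm by a multiple of $\sqrt{\log p/n}+s\log p/n$. Hence that estimator is optimal among polynomial-time methods up to a factor $n^{o(1)}$, both entrywise and in supremum norm, without the condition $p>s^2$.

\subsection{Estimators with unlimited running time}\label{sec:gap}
The restriction to polynomial time in Theorem \ref{main} cannot be removed.

\begin{prop}\label{gap}
Let $p=\mathcal O(n)$ and $s\le n^{3/4}$. There is an estimator $\hat\theta$ with
\[
\sup_{\Theta\in\U(I,s)}n\,\E_\Theta(\hat\theta-\Theta_{12})^2\le1+p/n+o(1).
\]
\end{prop}
For example, let $s=n^{0.51}$. For $p=n/2$, the normalized risk on this neighbourhood is asymptotically at most $3/2$ with exhaustive search and at least $2$ in polynomial time. For $p=2n$ the two values are $3$ and $\infty$.

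\section{Further comparison to previous work}\label{sec:comparison}
The lower bounds of \citet{ren} and \citet{cg} hide a sparse vector which no test can detect, and this limits its support to about $\sqrt p$ coordinates. Our perturbations need not be undetectable. Only their signs are hidden, and a sign is invisible unless all $r$ blocks of the path are examined together. This resembles the moment matching used for dense models by \citet{vg} and \citet{kv}. The analysis of \citet{xh} assumes that the sparsity is polynomially smaller than $\sqrt p$, and in that range a single coordinate shows no computational gap.

Lemma \ref{transfer} rests on an idea of \citet{nr}. They smooth a test, subtract its low-degree part, and observe that the remainder would detect a planted clique if its mean were not negligible. We carry out this argument for Gaussian signals which are random linear images of a planted submatrix. The conversion of bits into Gaussian variables is as in \citet{mw}, and the use of random rotations to produce Gaussian factors follows \citet{bb}. The way we combine Gaussian power bounds is familiar from \citet{drs}. The estimator in Proposition \ref{gap} is a second-order correction of the type introduced by \citet{robins}. The new ingredients are the path submodels, the evaluation of their information, and their superposition into a least favourable family with the exact constant.

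\section{Conclusions}\label{sec:conclusions}
Under the planted clique hypothesis, polynomial-time inference on an entry of a sparse precision matrix has two regimes. Below $\sqrt n/\log p$ non-zero entries per row, the nuisance parameters cost nothing asymptotically. Above $n^{1/2+\delta}$, each variable costs one observation, exactly as if there were no sparsity. Two questions are not settled here. The first is the behaviour between $\sqrt n/\log p$ and $n^{1/2+o(1)}$. The second is the best polynomial-time rate when $n\le p=\mathcal O(n)$, for which we show only that it is slower than $n^{-1/2}$.

\newpage
\section*{Supplementary material}
Section \ref{sec:prelim} collects known facts and evaluates the polynomials $\ell_r^\omega$. Section \ref{sec:proofs} proves the results of Section \ref{sec:results}.

Our reductions are described with real numbers, which is justified as follows. Adding Gaussian noise of exponentially small variance to the data changes their law by an exponentially small amount in total variation, in all models considered. We may therefore assume that a method adds such noise before rounding. The law of its output is then Lipschitz in the data, in total variation, with constant $\exp(n^{\mathcal O(1)})$. Consequently the linear algebra and the sampling below can be performed with polynomially many digits and exponentially small error. Deterministic quantities are built into the circuits.

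\section{Preliminary results: Hermite expansions}\label{sec:prelim}
Recall that $\E h_\alpha(Z)h_{\alpha'}(Z)=\alpha!\,1_{\alpha=\alpha'}$ and $\E h_\alpha(M+Z)=M^\alpha$. For bounded $g$,
\begin{equation}\label{taylor}
\E g(M+Z)=\sum_\alpha\frac{M^\alpha}{\alpha!}\,\E[g(Z)h_\alpha(Z)].
\end{equation}
The operator $g\mapsto\E g(\rho\,\cdot+\sqrt{1-\rho^2}Z)$ multiplies $h_\alpha$ by $\rho^{|\alpha|}$. We also use two published results, both valid when the number of variables depends on $n$.
\begin{enumerate}[label=F\arabic*]
\item\label{fcw} \citep{cw} If $Q\neq0$ is a polynomial of degree at most $D$, then $\PP(|Q(Z)|\le t\|Q\|_{L_2})\le CDt^{1/D}$ for all $t>0$, with $C$ universal.
\item\label{fm} \citep{np,pt} Let $d_1,\dots,d_R$ be fixed distinct positive integers. Let $Q_{n,r}$ be a linear combination of the $h_\alpha$ with $|\alpha|=d_r$. If $\E Q_{n,r}(Z)^2=1$ and $\E Q_{n,r}(Z)^4\to3$ for each $r$, then $(Q_{n,r}(Z))_{r\le R}$ converges in law to $\mathcal N(0,I_R)$.
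\end{enumerate}

\begin{lemma}\label{score}
Fix $r$ and $\epsilon$, and let $q\ge cn$. Then $\|\ell_r^\pm\|_{L_2}\to0$ and
\[
\Big\|\frac{\ell_r^+-\ell_r^-}2-\frac{(-\lambda)^r}{(q)_r}P_r\Big\|_{L_2}=o\big(\kappa\lambda^r(n/q)^{r/2}\big),
\]
where $P_r$ is a linear combination of the $h_\alpha$ with $|\alpha|=2r$ and
\begin{equation}\label{var}
\|P_r\|_{L_2}^2=(q)_r(n-2)_{r-1}\big(\|x\|^2\|x'\|^2+\langle x,x'\rangle^2\big).
\end{equation}
If in addition $q\le Cn$ and $x,x'\ne0$, then $(P_r(Z)/\|P_r\|_{L_2})_{r\le R}$ converges in law to $\mathcal N(0,I_R)$ for each fixed $R$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{score}]
After a rotation of $\R^n$, we may assume that $x$ and $x'$ are supported on rows $1$ and $2$. View $\alpha$ as a bipartite multigraph on rows and columns. Its \emph{type} is $(d,d_0,d_1,d_2)$, where $d=|\alpha|$ is the number of edges, $d_0$ the number of edges at rows $1$ and $2$, $d_1$ the number of other rows used, and $d_2$ the number of columns used.

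The law of $S$ is invariant under a sign change of any column, and of any row $i\ge3$. So $\E S^\alpha=0$ unless all these vertices have even degree. In that case $d$ and $d_0$ are even, $d\ge2d_2$ and $d\ge d_0+2d_1$.

The columns of $\alpha$ all lie in blocks with probability at most $(rk/q)^{d_2}$. The coordinates of $f_l$ have moments of order one, except in rows $1$ and $2$, where their size is $\mathcal O(\sqrt k)$. Hence
\[
|\E S^\alpha|\le C(\lambda/k)^{d/2}(k/q)^{d_2}k^{d_0/2}.
\]
There are at most $Cn^{d_1}q^{d_2}$ multi-indices of a given type. Their contribution to $\|\ell_r^\omega\|_{L_2}^2$ is therefore at most
\begin{equation}\label{type}
C\,\kappa^{3d+d_0}\,(\kappa^2n/q)^{d_2}\,n^{-(d-d_0-2d_1)/2}.
\end{equation}
The number of types is bounded, so $\|\ell^\pm_r\|_{L_2}\to0$.

Next we identify the moments that depend on $\omega$. Condition on the blocks, and suppose that block $l$ contains no column of $\alpha$. Change the signs of $\omega$, of $\xi_l,\dots,\xi_r$ and of $u_{l+1},\dots,u_r$. This leaves $S$ unchanged outside block $l$, so the conditional moment does not depend on $\omega$. Nor does it depend on $\omega$ if $d_0=0$. Thus only types with $d_2\ge r$, $d\ge2r$ and $d_0\ge2$ contribute to $\ell_r^+-\ell_r^-$. For the type $(2r,2,r-1,r)$, the bound \eqref{type} equals $C\kappa^2\lambda^{2r}(n/q)^r$. For all other such types it is of smaller order.

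It remains to compute the leading type. If $d=2r$, only the event that each block $l$ contains exactly one column $j_l$ of $\alpha$ matters, and each $j_l$ has degree two. For given distinct $j_1,\dots,j_r$, this event has probability $k^r/(q)_r$. Write $W$ for the argument of the polynomials, $W_j$ for its columns, and $H_j:=W_jW_j^T-I$. The degree $2r$ part of $(\ell_r^+-\ell_r^-)/2$ is then the coefficient of $\omega$ in
\[
\frac{\lambda^r}{(q)_r}\sum_{j_1,\dots,j_r\ \mathrm{distinct}}\E\prod_{l=1}^r\tfrac12(f_{l-1}-f_l)^TH_{j_l}(f_{l-1}-f_l).
\]
Expand each quadratic form. By the same sign change, only the product of the $r$ cross terms depends on $\omega$. Its expectation is $(-1)^r\omega\,x^TH_{j_1}\cdots H_{j_r}x'$. Keeping the terms of the leading type, we obtain the asserted approximation with
\[
P_r:=\sum x_{i_0}(H_{j_1})_{i_0i_1}\cdots(H_{j_r})_{i_{r-1}i_r}x'_{i_r}.
\]
The sum is over $i_0,i_r\in\{1,2\}$, distinct $i_1,\dots,i_{r-1}\ge3$ and distinct $j_1,\dots,j_r$.

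For $r=1$, $P_1=\sum_jx^TH_jx'$ is a sum of $q$ independent copies of a centred quadratic form. This gives \eqref{var}, and the normalized fourth moment tends to $3$.

For $r\ge2$, sum over $i_0$ and $i_r$ first. The terms are then indexed by self-avoiding walks $(j_1,i_1,\dots,i_{r-1},j_r)$. Each term is $\langle x,W_{j_1}\rangle\langle x',W_{j_r}\rangle$ times the product of the entries of $W$ along the walk. It is correlated only with itself and with the term of the reversed walk, which gives \eqref{var}.

In the fourth moment, four walks contribute only if each edge, and hence each vertex, belongs to at least two of them. They then have at most $2(2r-1)$ vertices in total. In case of equality each vertex lies in exactly two walks. By connectedness, the walks then form two vertex-disjoint pairs, equal up to reversal within each pair. When $cn\le q\le Cn$, these configurations contribute $(3+o(1))\|P_r\|_{L_2}^4$. The others contribute $\mathcal O(n^{4r-3}\|x\|^4\|x'\|^4)=o(\|P_r\|_{L_2}^4)$. Now apply \ref{fm}.
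\end{proof}

\section{Proofs for Section \ref{sec:results}}\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{transfer}]
Suppose that the bound fails for infinitely many $n$, and consider only those $n$. We construct a test contradicting \ref{pc}. Let $N:=\lfloor\min(n/4,q/r)\rfloor$. For $k$-element sets $K,K'\subset\{1,\dots,N\}$, consider the $N\times N$ matrix $M_0:=\mathbf 1_K\mathbf 1_{K'}^T/\log n$.

\medskip\noindent
\emph{Step 1: a random contraction which maps $M_0$ to a path.}
Draw $f_0,\dots,f_r$ as in \eqref{path}. Let $z_l$ be a unit vector parallel to $\E f_l$, chosen arbitrarily if $\E f_l=0$, and put $c_l:=\langle f_l,z_l\rangle/\|f_l\|$. Since $\|\E f_l\|^2\le2k$ and $k/N\ge4k/n$, the event
\[
\mathcal E:=\{\|f_l\|\le2\sqrt n\text{ and }c_l^2\le k/N\text{ for all }l\}
\]
has probability at least $1-Ce^{-ck}$. On $\mathcal E$ define the unit vectors
\[
y_l:=c_lk^{-1/2}(e_1+\dots+e_N)+(1-c_l^2N/k)^{1/2}e_{N+1}\in\R^n .
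\]
Draw independent orthogonal matrices $O_l$, uniformly subject to $O_ly_l=z_l$. Let $F_l$ consist of the first $N$ columns of $\|f_l\|O_l$.

Whatever the set $K$, the inner product of $y_l$ with $\mathbf 1_K/\sqrt k$ is $c_l$. So $F_l\mathbf 1_K/\sqrt k$ has the same length and the same $z_l$-component as $f_l$, and its remaining component has a uniform direction. The law of $f_l$ is invariant under rotations fixing $z_l$. Hence, on $\mathcal E$, these vectors have the joint law of $f_0,\dots,f_r$.

Next choose an ordered list of $rN$ distinct basis vectors of $\R^q$ uniformly, give them independent signs, and arrange them as the columns of $q\times N$ matrices $U_1,\dots,U_r$. The vectors $U_l\mathbf 1_{K'}/\sqrt k$ have the joint law of $u_1,\dots,u_r$. The random linear map
\[
\A M:=1_{\mathcal E}\,\frac{\sqrt\lambda\log n}{k}\sum_{l=1}^r(F_{l-1}-F_l)MU_l^T
\]
does not depend on $K,K'$, and $\A M_0$ has the law of $S1_{\mathcal E}$. With respect to Frobenius norms, $\|\A\|\le\rho:=4r\kappa\log n$. Since $D\ge5/\epsilon$, we have $\rho^D\le n^{-4}$ for large $n$.

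\medskip\noindent
\emph{Step 2: a statistic which detects $M_0$.}
Let
\[
g(M):=\E\psi\big(\A M+(I-\A\A^*)^{1/2}Z\big),
\]
and define $\tilde g$ in the same way with $\A/\rho$ in place of $\A$. Comparing covariances gives $g(M)=\E\tilde g(\rho M+\sqrt{1-\rho^2}Z)$. Since $0\le\tilde g\le1$, for each fixed $M_1$
\begin{equation}\label{tail}
\text{the part of degree}>D\text{ of }g(M_1+\cdot)\text{ has $L_2$ norm at most }n^{-4}.
\end{equation}
Write $g=g^{\le}+g^{>}$, where $g^{\le}$ is the Hermite expansion of $g$ up to degree $D$.

For all real $t$ we have $\E g(tM_0+Z)=\E\psi(tS1_{\mathcal E}+Z)$. Expand both sides by \eqref{taylor} and compare the powers $t^0,\dots,t^D$. This shows that
\[
\E g^{>}(M_0+Z)=\E\psi(S1_{\mathcal E}+Z)-\sum_{|\alpha|\le D}\frac{\E(S1_{\mathcal E})^\alpha}{\alpha!}\,\E[\psi(Z)h_\alpha(Z)].
\]
Removing $1_{\mathcal E}$ changes the right side by at most $n^{\mathcal O(1)}e^{-ck}$. By our supposition, $|\E g^{>}(M_0+Z)|\ge n^{-2}/2$.

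From \eqref{tail} with $M_1=0$ we get
\[
\PP(|g^{>}(Z)|>n^{-3})\le n^{-2}.
\]
From \eqref{tail} with $M_1=M_0$, and since $g^{\le}$ is a polynomial of degree at most $D$, the function $g^{>}(M_0+\cdot)$ is within $n^{-4}$ in $L_2$ of a polynomial $Q$ of degree at most $D$ with the same mean. In particular $\|Q\|_{L_2}\ge n^{-2}/2$. By \ref{fcw},
\[
\PP(|g^{>}(M_0+Z)|\le4n^{-3})\le n^{-2}+CD(10/n)^{1/D}\to0,
\]
uniformly in $K,K'$.

A circuit of polynomial size evaluates $g^{>}$ to accuracy $n^{-3}$ with failure probability at most $n^{-2}$. Indeed, $g$ is estimated by repeated calls to $\psi$, and $g^{\le}$ has polynomially many coefficients. Comparing the absolute value of the result with $2.5n^{-3}$ gives a test of $Z$ against $M_0+Z$ with level $2n^{-2}$ and power tending to one.

\medskip\noindent
\emph{Step 3: graphs.}
Let $\varphi_1$ be the density of $\mathcal N(1/\log n,1)$ conditioned on $(-\infty,\frac12\log n]$. For large $n$ we have $\varphi_1\le2\varphi$. Given a graph on $2N$ vertices, split its vertices at random into two halves and form the $N\times N$ adjacency matrix between them. Replace each $1$ by a draw from $\varphi_1$ and each $0$ by a draw from $2\varphi-\varphi_1$. Apply the test of Step 2. Repeat this $n$ times, and reject if any repetition rejects.

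Under $G(2N,1/2)$ each matrix is standard normal, so the level is at most $2/n$. Suppose that a clique of size $2k$ is planted. A split divides it evenly with probability at least $1/(2k+1)$, so with probability tending to one some split does. For the first such split, the matrix is within $k^2e^{-c\log^2n}$ in total variation of $M_0+Z$. Hence the power tends to one. As $N\ge cn$ and $2k\le(2N)^{1/2-\epsilon/2}$ for large $n$, this contradicts \ref{pc}.
\end{proof}

We now superpose paths. Suppose that $q/n\to\gamma\in(0,1]$. Fix an integer $R\ge1$ and a number $T>0$, and let $(4R+1)\epsilon\le1/100$. Define
\begin{equation}\label{weights}
\pi_r:=w(\gamma/\lambda)^r\quad(1\le r\le R),\qquad \nu:=2w\kappa,\qquad m:=\lceil T/\nu\rceil,\qquad J:=\sum_{r=0}^R\gamma^r,
\end{equation}
where $w$ is chosen so that $\sum_r\pi_r=1$. Then $\nu$ is of order $\kappa^{4R+1}$, so $m=\mathcal O(n^{(4R+1)\epsilon})$ and $mk=o(n)$.

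Draw independent lengths $r_1,\dots,r_m$ from $\pi$. Given the lengths, let $S^{(1)},\dots,S^{(m)}$ be paths with the same ends $x,x'$. All their blocks are chosen uniformly subject to being disjoint, and their other ingredients are independent. Let $Q_j$ be the law of $Z+\sum_iS^{(i)}$ when the first $j$ paths have sign $-1$ and the others have sign $+1$.

\begin{lemma}\label{super}
Assume \ref{pc}. Suppose that $\|x\|^2/k\to1$, $\|x'\|^2/k\to1$ and $1+\langle x,x'\rangle^2/k^2\to\varsigma^2$, with $\varsigma>0$. Fix $0\le\tau<\tau'\le T$ and put $h_1:=(\tau'-\tau)\varsigma\sqrt{J-1}$. For a polynomial-time test $\psi$, let $\alpha_j:=\int\psi\,dQ_j$. Then
\[
\alpha_{\lfloor\tau'/\nu\rfloor}\le\Phi\big(\Phi^{-1}(\alpha_{\lfloor\tau/\nu\rfloor})+h_1\big)+o(1).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{super}]
Let $\I:=\varphi\circ\Phi^{-1}$, a concave and continuous function on $[0,1]$. Suppose that $\chi_n$ has mean zero and variance one and converges in law to $\mathcal N(0,1)$. For any random variable $\psi_n\in[0,1]$ and any real $y$, we have $\E\psi_n\chi_n\le y\E\psi_n+\E(\chi_n-y)_+$. The last expectation differs from its normal counterpart by $o(1)$ uniformly in $y$, because the Wasserstein distance $W_1$ tends to zero. Minimizing over $y$, and doing the same for $-\chi_n$, gives
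\begin{equation}\label{iso}
|\E\psi_n\chi_n|\le\I(\E\psi_n)+o(1).
\end{equation}

The laws $Q_{j-1}$ and $Q_j$ differ only in the sign of path $j$. Condition on the lengths and blocks of the other paths. They leave $q'=q-o(n)$ columns unused. Path $j$ still has length distribution $\pi$, and it is a path on these $q'$ columns. The other columns are independent of them and can be simulated. So $\psi$ induces a polynomial-time test $\psi'$ on $n\times q'$ matrices. Put $\alpha':=\E\psi'(Z)$. By Lemma \ref{transfer}, the conditional rejection probability when path $j$ has sign $\omega$ is
\[
\alpha'+\sum_{r=1}^R\pi_r\E[\psi'(Z)\ell_r^\omega(Z)]+\mathcal O(n^{-2}).
\]
By Lemma \ref{score}, this equals $\alpha'+o(1)$ for both signs. By the same lemma, $\sum_r\pi_r(\ell_r^+-\ell_r^-)(Z)$ is asymptotically normal after standardization, with mean zero and variance
\[
(4+o(1))\,\kappa^2\varsigma^2\sum_{r=1}^R\pi_r^2\lambda^{2r}\gamma^{-r}=(1+o(1))\,\nu^2\varsigma^2(J-1).
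\]
Since $n^{-2}=o(\nu)$, \eqref{iso} shows that the two conditional probabilities differ by at most $\nu\varsigma\sqrt{J-1}\,(\I(\alpha')+o(1))$.

The error terms are uniform in $j$ and in the conditioning. Indeed, Lemmas \ref{transfer} and \ref{score} apply to any sequence of worst cases, because the tests $\psi'$ obey a common polynomial size bound. Averaging and using the concavity and uniform continuity of $\I$, we get
\[
|\alpha_j-\alpha_{j-1}|\le\nu\varsigma\sqrt{J-1}\,\big(\I(\alpha_{j-1})+o(1)\big).
\]
Hence, for fixed $\eta'>0$, all large $n$ and all $j$,
\[
\int_{\alpha_{j-1}}^{\alpha_j}\frac{dy}{\I(y)+\eta'}\le\nu\varsigma\sqrt{J-1}.
\]
Sum over $\lfloor\tau/\nu\rfloor<j\le\lfloor\tau'/\nu\rfloor$. Take a subsequence along which the two end values converge, say to $\bar\alpha$ and $\bar\alpha'$, and let $\eta'\downarrow0$. If $\bar\alpha'>\bar\alpha$, we obtain $\int_{\bar\alpha}^{\bar\alpha'}dy/\I(y)\le h_1$. Since $(\Phi^{-1})'=1/\I$, in all cases $\bar\alpha'\le\Phi(\Phi^{-1}(\bar\alpha)+h_1)$. The right side is continuous in $\bar\alpha\in[0,1]$, and the lemma follows.
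\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $T>0$, $\eta\in(0,1)$ and an integer $R\ge1$. Choose $\epsilon$ with $(4R+1)\epsilon\le\min(\delta/2,1/100)$, let $q:=\min(p-2,n)$, and use the notation \eqref{weights}. If $\gamma=0$, take instead $R=0$, $J=1$ and no paths; the argument is then the classical parametric one.

\medskip\noindent
\emph{Step 1: the priors.}
Let $\Psi$ be the Schur complement of $\Theta_{0,(11)}$ in $\Theta_0$. It has spectrum in $[1/L,L]$ and at most $3s_0$ non-zero entries per row. We have $\Theta_0=AA^T$ with
\[
A:=\begin{pmatrix}\Theta_{0,(11)}^{1/2}&0\\[2pt] \Theta_{0,(21)}\Theta_{0,(11)}^{-1/2}&\Psi^{1/2}\end{pmatrix}.
\]
The vectors $A^Tv$ and $A^Tv'$ are supported on the first two coordinates. Rescaling $v$ and $v'$, we may assume that they are unit vectors $a,a'\in\R^2$. Put $H:=aa'^T+a'a^T$. Then
\[
\sigma^2=1+\langle a,a'\rangle^2=a^THa'=\|H\|_F^2/2 .
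\]

The matrix $\Psi^{1/2}$ need not be sparse, so we approximate it. Choose a polynomial $P$ with $(1-\eta)\sqrt y\le P(y)\le\sqrt y$ on $[1/L,L]$, and let
\[
B:=\Psi^{-1/2}P(\Psi),\qquad \zeta:=\frac1q\sum_{j\le q}(B^2)_{jj}.
\]
Then $(1-\eta)I\preceq B\preceq I$ and $(1-\eta)^2\le\zeta\le1$. It suffices to argue along subsequences on which $\sigma$ and $\zeta$ converge. Let $\varsigma:=\lim\sigma$ and $J':=\lim\sum_{r=0}^R(\gamma\zeta)^r$. Note that $J'\ge\max\{1,(1-\eta)^{2R}J\}$.

Fix $\tau\in[0,T]$. Draw the lengths and the vectors $u_l$ of $m$ paths as above, and pad the $u_l$ with zeros to length $p-2$. Put $\omega_i:=-1$ for $i\le\lfloor\tau/\nu\rfloor$ and $\omega_i:=1$ otherwise. Define three matrices.
\begin{itemize}
\item $U$ has all the vectors $u_l$ as its columns, which are orthonormal.
\item $\nabla$ is block diagonal. For each path it maps $(f_0,\dots,f_r)\in\R^{r+1}$ to $(f_{l-1}-f_l)_{l\le r}$.
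\item $\Gamma$ has two columns and one row for each factor $f_l$. For path $i$, the first row is $ba^T$, the last is $\omega_iba'^T$, and the others are zero.
\end{itemize}
Put $V:=\sqrt\lambda BU\nabla$ and $\Omega_\tau:=I+\tau H/\sqrt n$. Generate one observation $X$ by
\[
Y\sim\mathcal N(0,\Omega_\tau^{-1}),\qquad W:=Z+V(\Gamma Y+\xi),\qquad A^TX:=\binom YW,
\]
with $\xi$ standard normal and independent of $Y$. The precision matrix of $X$ is $\Theta=A\tilde\Theta A^T$, where
\begin{equation}\label{prec}
\tilde\Theta=\begin{pmatrix}\Omega_\tau+\Gamma^T\{I-(I+V^TV)^{-1}\}\Gamma&\ -\Gamma^TV^T(I+VV^T)^{-1}\\[2pt]-(I+VV^T)^{-1}V\Gamma&(I+VV^T)^{-1}\end{pmatrix}.
\end{equation}
Let $\Pi_\tau$ be the law of $\Theta$, and let $\PP_\tau$ be the joint law of $\Theta$ and $n$ observations.

We check that $\Pi_\tau$ is supported on $\U(\Theta_0,s)$ for large $n$. The range of $\tilde\Theta-I$ lies in $\R^2\oplus\operatorname{range}(BU)$. The matrix $A$ maps this space to the span of $\Theta_0e_1$, $\Theta_0e_2$ and the vectors $(0,P(\Psi)u_l)$. Together these vectors involve at most
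\[
2s_0+mRk(3s_0)^{\deg P}\le n^{1/2+\delta/2+o(1)}\le s/2
\]
coordinates. Furthermore $\|V\|\le2\sqrt\lambda$ and $\|\Gamma\|^2\le2mb^2=\mathcal O(n^{-0.49})$. So the blocks $(11)$, $(21)$ and $(22)$ of $\tilde\Theta-I$ have norms $\mathcal O(n^{-0.49})$, $\mathcal O(n^{-0.24})$ and $\mathcal O(\lambda)$. The required bounds on $\Theta-\Theta_0$ follow, because $\|A\|^2\le L$ and $A^Te_1,A^Te_2$ are supported on the first two coordinates.

\medskip\noindent
\emph{Step 2: the parameter.}
We claim that there is a number $\theta^*$, not depending on $\tau$, such that under $\Pi_\tau$
\begin{equation}\label{shift}
\sqrt n(\theta-\theta^*)/\sigma\to\varsigma J'\tau\quad\text{in probability}.
\end{equation}
We have $\theta=a^T\tilde\Theta_{(11)}a'$ and $V^TV=\lambda\nabla^TG\nabla$, where $G:=U^TB^2U$. Given the lengths, each entry of $G-\zeta I$ has mean zero and variance at most $3/k$. Indeed, the rows of $B^2$ have norm at most one, so the random signs contribute at most $2/k$, and the choice of the block contributes at most $1/k$ on the diagonal. By the resolvent identity, replacing $G$ by $\zeta I$ changes $\theta$ by at most
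\[
4\lambda\|\Gamma\|^2\|G-\zeta I\|=\mathcal O_{\PP}(n^{-0.49}m/\sqrt k)=o_{\PP}(n^{-1/2}).
\]

After this replacement the paths contribute separately. Let $\mathcal L_r$ be the Laplacian of the path graph on $\{0,\dots,r\}$, and let $E^{(r)}:=(I+\lambda\zeta\mathcal L_r)^{-1}$. By \eqref{prec} and the symmetry $E^{(r)}_{00}=E^{(r)}_{rr}$, a path of length $r$ and sign $\omega$ adds
\begin{equation}\label{one}
b^2\big\{2\langle a,a'\rangle(1-E^{(r)}_{00})-\omega\sigma^2E^{(r)}_{0r}\big\}
\end{equation}
to $\theta$. The Neumann series gives
\[
E^{(r)}_{0r}=(\lambda\zeta)^r+\mathcal O(\lambda^{r+1}),\qquad E^{(r)}_{00}=E^{(R)}_{00}+\mathcal O(\lambda^{r+1}).
\]
Therefore, for a deterministic $\theta'$ not depending on $\tau$,
\[
\theta=\theta'+\frac{\tau\sigma^2}{\sqrt n}-b^2\sigma^2\sum_{i\le m}\omega_i(\lambda\zeta)^{r_i}+\mathcal O\Big(b^2\sum_{i\le m}\lambda^{r_i+1}\Big)+o_{\PP}(n^{-1/2}).
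\]
Now $\E(\lambda\zeta)^{r_i}=w\sum_{r=1}^R(\gamma\zeta)^r$ and $\E\lambda^{2r_i}\le\E\lambda^{r_i}\le Rw$. Also $b^2=\kappa/\sqrt n$ and $mw=\mathcal O(1/\kappa)$. So the $\mathcal O$-term has expected size $\mathcal O(\lambda/\sqrt n)$, and the term before it has standard deviation $\mathcal O(\sqrt{\kappa/n})$. The mean of the latter exceeds its value at $\tau=0$ by
\[
2\lfloor\tau/\nu\rfloor\, b^2\sigma^2w\sum_{r=1}^R(\gamma\zeta)^r=\frac{\tau\sigma^2(J'-1)+o(1)}{\sqrt n}.
\]
This proves \eqref{shift}.

\medskip\noindent
\emph{Step 3: testing.}
Let $\tau<\tau'$ and $h:=(\tau'-\tau)\varsigma\sqrt J$. We claim that every polynomial-time test satisfies
\begin{equation}\label{tv}
\E_{\tau'}\psi-\E_\tau\psi\le2\Phi(h/2)-1+o(1).
\end{equation}
Let $\mathbf Y$ and $\mathbf W$ be the matrices formed by the $n$ copies of $Y$ and $W$. Condition on $\mathbf Y$, and take the ends $x=b\mathbf Ya$ and $x'=b\mathbf Ya'$. Under $\PP_\tau$, the matrix $\mathbf W$ can then be produced as follows. Draw a matrix from $Q_{\lfloor\tau/\nu\rfloor}$, append $p-2-q$ standard normal columns, multiply on the right by $B$, and add $Z(I-B^2)^{1/2}$. The operations after the first draw, and the passage to $\mathbf X$, take polynomial time and do not depend on $\tau$.

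The event $\|\mathbf Y^T\mathbf Y/n-I\|\le n^{-1/4}$ has probability tending to one under both laws. Lemma \ref{super} applies to any sequence of values of $\mathbf Y$ in this event. So, uniformly on the event,
\[
\E_{\tau'}[\psi\mid\mathbf Y]\le\Phi\big(\Phi^{-1}(\E_\tau[\psi\mid\mathbf Y])+h_1\big)+o(1).
\]
Consider an auxiliary experiment in which one observes $\mathbf Y$ and an independent variable $\chi$, distributed as $\mathcal N(0,1)$ under $\tau$ and as $\mathcal N(h_1,1)$ under $\tau'$. The test which rejects when $\chi>-\Phi^{-1}(\E_\tau[\psi\mid\mathbf Y])$ has level $\E_\tau\psi$ and power at least $\E_{\tau'}\psi-o(1)$.

Under $\tau$, the log-likelihood ratio of $\mathbf Y$ converges in law to $\mathcal N(-h_0^2/2,h_0^2)$, where $h_0^2=\lim(\tau'-\tau)^2\|H\|_F^2/2=(\tau'-\tau)^2\varsigma^2$. Since $h_0^2+h_1^2=h^2$, the log-likelihood ratio of $(\mathbf Y,\chi)$ converges to $\mathcal N(-h^2/2,h^2)$. The total variation distance in the auxiliary experiment thus tends to $2\Phi(h/2)-1$, which proves \eqref{tv}.

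\medskip\noindent
\emph{Step 4: averaging.}
Index the laws by $t:=\varsigma J'\tau\in[0,T']$, where $T':=\varsigma J'T\ge T$. Let $F_t$ be the distribution function of $\sqrt n(\hat\theta-\theta^*)/\sigma$ under the law with index $t$. Let $z'>z$. By \eqref{shift}, the event $\sqrt n|\hat\theta-\theta|\le z\sigma$ has probability at most $F_t(t+z')-F_t(t-z')+o(1)$ under this law. Moreover,
\[
\int_0^{T'}\{F_t(t+z')-F_t(t-z')\}\,dt\le2z'+\int_0^{(T'-2z')_+}\{F_t(t+z')-F_{t+2z'}(t+z')\}\,dt .
\]
Apply \eqref{tv} to the test $1\{\sqrt n(\hat\theta-\theta^*)/\sigma>t+z'\}$. The last integrand is then at most $2\Phi(z'\bar h)-1+o(1)$, where
\[
\bar h:=(1-\eta)^{-2R}J^{-1/2}\ge\sqrt J/J'.
\]
Let $\bar\PP$ be the average of the laws over $t\in[0,T']$. Fatou's lemma and $z'\downarrow z$ give, for every $z>0$,
\[
\limsup\bar\PP\big(\sqrt n|\hat\theta-\theta|\le z\sigma\big)\le2\Phi(z\bar h)-1+2z/T .
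\]
This bound does not depend on the subsequence, so it bounds the left side of \eqref{cover}. By Fatou's lemma again, the left side of \eqref{mse} is at least
\[
\int_0^\infty2z\,\big(2-2\Phi(z\bar h)-2z/T\big)_+\,dz,
\]
which increases to $\bar h^{-2}$ as $T\to\infty$. Finally let $T\to\infty$, then $\eta\to0$, and then, if $\gamma>0$, $R\to\infty$. Since $\bar h\to\sqrt{1-\gamma}$, both assertions follow.
\end{proof}

\subsection{Proofs for Section \ref{sec:ci}}
\begin{proof}[Proof of Corollary \ref{ci}]
We may take $i,j\in\{1,2\}$. For the lower bound in (ii), apply \eqref{cover} with $\Theta_0=I$ to the midpoint of $\hat I$. Since $\sigma_{ij}/\sigma\to1$ uniformly on $\U(I,s)$, every admissible $z$ satisfies $1-\alpha\le2\Phi(z\sqrt{1-\gamma})-1$. For the lower bound in (i), use the same proof with $R=0$, in which only a $2\times2$ block of $I$ is perturbed.

For the upper bound in (i), Theorem 1 and Lemma 2 of \citet{jvdg17} show that, when $s=o(\sqrt n/\log p)$, the de-sparsified nodewise Lasso is asymptotically $\mathcal N(\Theta_{ij},\sigma_{ij}^2/n)$ and has a consistent variance estimator, uniformly over $\G(s,L)$.

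For the upper bound in (ii), let $\gamma<1$. The inverse of the block $((\mathbf X^T\mathbf X)^{-1})_{(11)}$ has the Wishart distribution with $n-p+2$ degrees of freedom and scale matrix $\Theta_{(11)}^{-1}$. So $(n-p+2)((\mathbf X^T\mathbf X)^{-1})_{(11)}$ is distributed as the inverse sample covariance matrix of $n-p+2$ bivariate observations with precision matrix $\Theta_{(11)}$. By the delta method, its $(i,j)$ entry is asymptotically $\mathcal N(\Theta_{ij},\sigma_{ij}^2/(n-p))$, uniformly over $\G(s,L)$. The plug-in estimator of $\sigma_{ij}$ is uniformly consistent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{reg}]
Let $\beta_0$ be the value of $\beta$ at $\Theta_0$. Take $v:=-e_1/\Theta_{0,11}$ and $v':=e_2+\beta_0e_1$. On $\U(\Theta_0,s)$,
\[
\theta=\frac{\Theta_{11}}{\Theta_{0,11}}(\beta-\beta_0)=\beta-\beta_0+\mathcal O(n^{-2/3}).
\]
Moreover $v^T\Theta_0v'=0$, $v^T\Theta_0v=1/\Theta_{0,11}$ and $v'^T\Theta_0v'=\Theta_{0,22}-\Theta_{0,12}^2/\Theta_{0,11}$. This gives the stated $\sigma^2$. Apply Theorem \ref{main} to $\hat\beta-\beta_0$.
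\end{proof}

\subsection{Proofs for Section \ref{sec:rates}}
\begin{proof}[Proof of Theorem \ref{rates}]
Take $i,j\in\{1,2\}$. Fix $r>2/\delta$, and then $\epsilon\le1/100$ with $4r\epsilon<\epsilon_0$. Use the model \eqref{prec} with $A$, $B$ and $\Omega_\tau$ equal to identity matrices, $a=e_i$, $a'=e_j$ and $q=p-2$. Take $m:=\lfloor(s-2)/(rk)\rfloor$ paths, all of length $r$. Then $\Theta-I$ involves at most $s$ variables. Since $\|\Gamma\|^2\le2$, it has norm $\mathcal O(\sqrt\lambda)$. So $\Theta\in\G(s,L)$ for large $n$.

Compare the prior with all signs $+1$ to the prior with all signs $-1$. Here $G=I$, so by \eqref{one} the entry $\Theta_{ij}$ is constant under each prior. The two values differ by at least
\[
mb^2\lambda^r\ge c\,s\,n^{-1-4r\epsilon}>2s/n^{1+\epsilon_0}.
\]
Reverse the signs one at a time. As before, condition on $\mathbf Y$ with $\|\mathbf Y^T\mathbf Y/n-I\|\le n^{-1/4}$ and on the blocks of the other paths. At least $n^{1+\delta}/2$ columns remain unused. By Lemmas \ref{transfer} and \ref{score}, each reversal changes the rejection probability of a polynomial-time test by $\mathcal O(n^{-r\delta/2}+n^{-2})$, uniformly. Since $m\le n$, the total change tends to zero. Hence the test which selects the value nearer to $\hat\theta$ has error probabilities summing to $1-o(1)$. An error forces $|\hat\theta-\Theta_{ij}|\ge s/n^{1+\epsilon_0}$.
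\end{proof}

\subsection{Proofs for Section \ref{sec:gap}}
\begin{proof}[Proof of Proposition \ref{gap}]
Write an observation as $(Y_1,Y_2,W)$, and put $\Sigma:=\Theta^{-1}$ and $\mu_a:=\E Y_aW$ for $a=1,2$. All bounds below are uniform over $\U(I,s)$. The matrix $\Sigma-I=-\Sigma\Delta$ has norm $o(1)$ and is supported on the same principal submatrix as $\Delta$. Also $\|\mu_a\|\le2n^{-1/5}$. Since $\Theta_{(11)}=I+\mathcal O(n^{-1/3})$, the Schur complement formula for $\Theta_{(11)}^{-1}$ gives
\[
\Theta_{12}=-\Sigma_{12}+\mu_1^T\Sigma_{(22)}^{-1}\mu_2+\mathcal O(n^{-2/3}).
\]

Let $\hat\Sigma$ be the empirical second moment matrix of $W$ in the first $n_1:=\lceil n/\log n\rceil$ observations. For symmetric $M$, let $\|M\|_{[s]}$ be the maximum of $|y^TMy|$ over unit vectors with $\|y\|_0\le s$. Let $\tilde\Sigma$ minimize $\|\tilde\Sigma-\hat\Sigma\|_{[s]}$ over all values of $\Sigma_{(22)}$ allowed by $\U(I,s)$. The difference $\tilde\Sigma-\Sigma_{(22)}$ involves at most $s$ variables, so
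\[
\E\|\tilde\Sigma-\Sigma_{(22)}\|^2\le4\,\E\|\hat\Sigma-\Sigma_{(22)}\|_{[s]}^2\le Cs\log n/n_1 .
\]
The last step is Bernstein's inequality with a union bound over a $1/4$-net of the unit sphere on each support, at most $(9p)^s$ points in all.

Put $M:=\tilde\Sigma^{-1}$, so that $\|M-I\|=o(1)$. From the remaining $n_2:=n-n_1$ observations compute
\[
\hat\theta:=-\frac1{n_2}\sum_iY_{i1}Y_{i2}+\frac1{n_2(n_2-1)}\sum_{i\ne j}Y_{i1}W_i^TMW_jY_{j2}.
\]
Given $M$, the bias is $\mu_1^T(M-\Sigma_{(22)}^{-1})\mu_2+\mathcal O(n^{-2/3})$. Its mean square is $\mathcal O(n^{-4/5-1/4}\log^2n)=o(1/n)$.

In the Hoeffding decomposition of $\hat\theta$ given $M$, the linear part has variance
\[
n_2^{-1}\operatorname{var}\big(-Y_1Y_2+Y_1W^TM\mu_2+Y_2W^TM\mu_1\big)=(1+o(1))/n .
\]
Let $C_{ab}:=\operatorname{cov}(Y_aW,Y_bW)=\Sigma_{ab}\Sigma_{(22)}+\mu_b\mu_a^T$, which is within $o(1)$ of $1_{a=b}I$ in operator norm. The degenerate part has variance
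\[
\frac{\operatorname{tr}(MC_{11}MC_{22})+\operatorname{tr}(MC_{21}MC_{21})}{n_2(n_2-1)}=(1+o(1))\frac{p-2}{n^2}.
\]
Adding the three contributions completes the proof.
\end{proof}

\end{document}
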